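\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\let\defn=\textbf
\newcommand{\w}{\mathbf{w}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
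\DeclareMathOperator{\size}{size}

\begin{document}

\title{A measurable Tits alternative for quasi-pmp graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quasi-pmp Borel graph contained in the orbit equivalence relation of a free action of a countable linear group, over any field, is either amenable or contains a nonamenable Borel subforest. The same holds for hyperbolic groups and mapping class groups. No invariant measure and no extension of the probability space are needed. For finitely generated such groups, every ergodic nonamenable pmp subrelation contains the orbits of a free ergodic action of $\FF_2$. The proof combines a specialization theorem for linear cocycles with ping-pong along a reversible random walk. We also show that an arbitrary locally countable quasi-pmp graph has a nonamenable subforest as soon as its connectedness relation has one.
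\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group containing the free group $\FF_2$ is nonamenable, and the Day--von Neumann question asked for the converse. The converse fails in general, but Tits \cite{Tits} proved it for linear groups. This article proves the counterpart of his theorem for measured graphs and countable Borel equivalence relations (\defn{CBERs}).

For a locally countable Borel graph $G$ on a standard probability space $(X,\mu)$, we write $\EE_G$ for its connectedness relation. A CBER, or a graph generating it, is \defn{pmp} if Borel bijections that move points within their classes preserve $\mu$. It is \defn{quasi-pmp} if they preserve null sets. In this setting amenability coincides with hyperfiniteness off a null set \cite{CFW}. We call $G$ \defn{nowhere amenable} if it is nonamenable on each non-null invariant Borel set. The role of $\FF_2$ is played by nonamenable Borel forests, and relations generated by Borel forests are called \defn{treeable}.

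\subsection{Overview of the measurable Day--von Neumann question}

Kechris and Miller \cite{KM} asked whether every nonamenable CBER contains a nonamenable treeable subrelation. For ergodic pmp relations, Gaboriau and Lyons \cite{GL} asked for the orbits of a free ergodic action of $\FF_2$. Positive answers have come from two sources.

One source is independent randomness. The answer is positive for Bernoulli shifts of nonamenable groups \cite{GL,Bowen19}, and for Bernoulli extensions, with atomless base, of ergodic nonamenable pmp relations \cite{BHI}.

The other is negative curvature. Ghys \cite{Ghys} and Gaboriau \cite{Gab} treated pmp graphs with infinitely many ends. Bowen \cite{Bowen18} proved a Tits alternative for pmp relations acting properly on bundles of hyperbolic spaces, which is the closest precedent for our work. Without an invariant measure one must also account for the Radon--Nikodym cocycle $\w$. An end is \defn{nonvanishing} if $\w$ does not tend to $0$ at it. Chen, Terlov and Tserunyan proved the following.

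\begin{theorem}[Chen--Terlov--Tserunyan \cite{CTT}]\label{thm:CTT}
A locally finite quasi-pmp Borel graph with at least three nonvanishing ends in almost every component contains a nowhere amenable Borel subforest.
\end{theorem}

Neither source covers an arbitrary subrelation of a free action of $\mathrm{SL}_3(\ZZ)$, even a pmp one. The theorem of Tits does not apply either. A subrelation need not contain the graph of any nontrivial group element, and a free subgroup can act amenably when the measure is only quasi-invariant.

\subsection{The Tits alternative and the main results}

\begin{theorem}[Measurable Tits alternative]\label{thm:main}
Let $\Gamma$ be a countable linear group over any field, a hyperbolic group, or the mapping class group of an orientable surface of finite type. Let $G$ be a quasi-pmp Borel graph on $(X,\mu)$ that is contained in the orbit equivalence relation of a free Borel action of $\Gamma$. Then $X$ splits into $\EE_G$-invariant Borel sets $X_0,X_1$ such that $G|X_0$ is amenable and $G|X_1$ contains a nowhere amenable spanning Borel subforest.
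\end{theorem}

If the forest is only required to lie in the equivalence relation, it can be made ergodic. This answers the question of Gaboriau and Lyons for these relations.

\begin{theorem}\label{thm:ergodic}
Let $\Gamma$ be a finitely generated group as in Theorem~\ref{thm:main}. Let $E$ be an ergodic nonamenable quasi-pmp CBER contained in the orbit equivalence relation of a free Borel action of $\Gamma$. Then $E$ has an ergodic nonamenable treeable subrelation. If $E$ is pmp, it contains almost every orbit of a free ergodic pmp action of $\FF_2$.
\end{theorem}

The action enters only through the cocycle into $\Gamma$ that it defines, and all we need is that this cocycle is nonamenable (Definition~\ref{def:amenable}). This gives a criterion that applies to every graph.

\begin{theorem}\label{thm:criterion}
For a locally countable quasi-pmp Borel graph $G$, the following are equivalent.
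\begin{enumerate}[(i)]
\item $G$ contains a nonamenable Borel subforest.
\item $\EE_G$ has a nonamenable treeable subrelation.
\item Some Borel subrelation of $\EE_G$ has a nonamenable cocycle into a group as in Theorem~\ref{thm:main}, or into the locally compact group $\GL_d(k)$ for a local field $k$.
\end{enumerate}
\end{theorem}

\begin{remark}[Method and precedents]
The proof has four steps.
\begin{enumerate}[(1)]
\item A nonamenable linear cocycle stays nonamenable under some specialization to a global field. For groups, specialization is familiar from \cite{EMO}. Our argument for cocycles uses discrete valuations as in \cite{GHW}, and averages over sectors of buildings as in \cite{Lec}.
\item A reversible random walk then has positive drift. This is the classical entropy argument \cite{KV,Kai}.
\item Long pieces of trajectories play ping-pong. For groups this idea appears in \cite{Gui,Aoun}, and we verify freeness by a form of the avalanche principle \cite{GS}. Atkinson's recurrence theorem \cite{Atk} lets us choose pieces whose endpoints have comparable weights, which makes the forest nonamenable.
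\item A sparse part of the forest is routed through $G$. The result has many nonvanishing ends, and Theorem~\ref{thm:CTT} removes its cycles.
\end{enumerate}
\end{remark}

\subsection{Future directions}

The subforest built in \cite{CTT} is ergodic when the graph is. We obtain ergodicity only for subrelations.

\begin{question}
If $G$ is ergodic, can the subforest in Theorem~\ref{thm:main} be chosen ergodic?
\end{question}

\begin{question}
Does Theorem~\ref{thm:main} hold for $\mathrm{Out}(\FF_n)$, or for $\mathrm{CAT}(0)$ groups?
\end{question}

\subsection*{Organization}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:pingpong} constructs forests inside equivalence relations, and Section~\ref{sec:routing} moves them into a prescribed graph. Section~\ref{sec:appl} deduces the theorems above and some further consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quasi-pmp graphs and forests}

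Graphs are symmetric and irreflexive. We use without comment the standard consequences of the Lusin--Novikov and Feldman--Moore theorems \cite{KM}. In particular, a locally countable Borel graph is a countable union of Borel matchings, every Borel subset of a CBER contains a maximal Borel partial injection, and a locally finite Borel graph has a proper Borel coloring by $\NN$. Invariant null sets are discarded freely.

The \defn{Radon--Nikodym cocycle} of a quasi-pmp CBER $E$ is written $\w^x(y)$ and read as the weight of $y$ relative to $x$. For Borel $f\ge0$ it satisfies
\[
\int\sum_{y\in[x]_E}f(x,y)\,d\mu(x)=\int\sum_{x\in[y]_E}f(x,y)\,\w^y(x)\,d\mu(y).
\]
Hence the measure on $E$ given by
\begin{equation}\label{eq:size}
\size(F):=\frac12\int\sum_{y:\,(x,y)\in F}\min\{1,\w^x(y)\}\,d\mu(x)
\end{equation}
is invariant under the flip $(x,y)\mapsto(y,x)$. For pmp graphs, size is cost.

\begin{lemma}\label{lem:size}
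An amenable Borel forest $F\subseteq E$ on a Borel set $Y$ has $\size(F)\le\mu(Y)$.
\end{lemma}

\begin{proof}
By hyperfiniteness and monotone convergence we may assume that the components are finite. Orient each one towards a root chosen in a Borel way. At most one edge leaves each vertex, so the oriented edges have size at most $\mu(Y)/2$. The same holds for their flips.
\end{proof}

\begin{definition}
A Borel forest $T$ on a non-null Borel set $Y$ is \defn{thick} if its degrees are at most $10^6$, every edge $(x,y)$ has $\frac12\le\w^x(y)\le2$, and $\size(T)>10^5\mu(Y)$.
\end{definition}

The constants are chosen for Section~\ref{sec:routing}. By Lemma~\ref{lem:size}, thick forests are nonamenable.

A subset of a class $[x]_E$ is \defn{nonvanishing} if, for some $\eps>0$, it has infinitely many points $y$ with $\w^x(y)\ge\eps$. In a connected locally finite graph, a set with finite boundary is nonvanishing if and only if it contains a nonvanishing end; this follows from compactness \cite[Section~2]{CTT}. We also use the theorem of Tserunyan and Tucker-Drob \cite{TTD}: a quasi-pmp Borel forest is amenable if and only if almost all of its components have at most two nonvanishing ends.

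\subsection{Amenable cocycles}

Let $E$ be a quasi-pmp CBER on $(X,\mu)$. Fix a probability measure on $E$ equivalent to \eqref{eq:size}. Statements about the measure of a set of pairs refer to it. Let $H$ be a locally compact second countable (\defn{lcsc}) group with left Haar measure. A \defn{cocycle} is a Borel map $\alpha:E\to H$ with $\alpha(x,z)=\alpha(x,y)\alpha(y,z)$.

\begin{definition}\label{def:amenable}
The cocycle $\alpha$ is \defn{amenable} if there are Borel maps $p_n$ from $X$ to the probability densities in $L^1(H)$ such that
\begin{equation}\label{eq:reiter}
\|p_n(x)-\alpha(x,y)p_n(y)\|_1\longrightarrow0\quad\text{in measure on }E.
\end{equation}
If $H$ is countable and $D$ is a countable $H$-set, then $\alpha$ is \defn{$D$-amenable} if \eqref{eq:reiter} holds for some Borel maps $p_n:X\to\Prob(D)$.
\end{definition}

Passing to a subsequence gives convergence almost everywhere. For a countable group $\Gamma$, the following facts are immediate.
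\begin{itemize}
\item Amenability passes to subrelations, and implies $D$-amenability for every nonempty $D$.
\item A cocycle that is $D_1$-amenable and $D_2$-amenable is $(D_1\times D_2)$-amenable.
\item If $\alpha$ takes values in $\Lambda\le\Gamma$, its amenability does not depend on which group is the target, because there are $\Lambda$-equivariant maps in both directions. If $\Lambda$ is amenable, so is $\alpha$.
\item If $E$ is an increasing union of subrelations on which $\alpha$ is amenable, then $\alpha$ is amenable.
\end{itemize}

\begin{lemma}\label{lem:transitive}
Let $\alpha:E\to\Gamma$ be $D$-amenable. Suppose that for each $\delta\in D$, with stabilizer $\Gamma_\delta$, the restriction of $\alpha$ to the subrelation $\alpha^{-1}(\Gamma_\delta)$ is amenable. Then $\alpha$ is amenable.
\end{lemma}

\begin{proof}
Let $\tilde E$ be the relation on $X\times D$ that identifies $(y,\delta)$ with $(x,\alpha(x,y)\delta)$, and lift $\alpha$ to $\tilde E$. By hypothesis the lift is amenable on each set $X\times\{\delta\}$. Amenability passes from a set to its saturation: take a Borel retraction $r$ within classes and replace $p_n$ by $z\mapsto\alpha(z,rz)p_n(rz)$. Countably many such saturations cover $X\times D$, so the lift is amenable. Let $q_m(x,\delta)\in\Prob(\Gamma)$ witness this, with convergence almost everywhere.

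Let $p_n$ witness $D$-amenability and put $p(x):=\sum_\delta p_n(x)(\delta)\,q_m(x,\delta)$. For $g=\alpha(x,y)$,
\[
\|p(x)-gp(y)\|_1\le\|p_n(x)-gp_n(y)\|_1+\sum_\delta p_n(y)(\delta)\,\|q_m(x,g\delta)-gq_m(y,\delta)\|_1.
\]
Choose first $n$ and then $m$ large.
\end{proof}

Call $\alpha$ \defn{proper} if for every $x$ and every compact $C\subseteq H$, only finitely many $y\in[x]_E$ have $\alpha(x,y)\in C$.

\begin{lemma}\label{lem:proper}
If $E$ has a proper amenable cocycle, then $E$ is amenable.
\end{lemma}

\begin{proof}
Fix a proper continuous function $f:H\to[0,\infty)$. Let $r(x,h)$ be the point $y\in[x]_E$ minimizing $f(h^{-1}\alpha(x,y))$, with ties broken by a Borel linear order on $X$. Then $r(x,\alpha(x,x')h)=r(x',h)$. So the probability measures $\lambda_n(x):=r(x,\cdot)_*p_n(x)$ on $[x]_E$ satisfy $\|\lambda_n(x)-\lambda_n(x')\|_1\to0$ for almost every $(x,x')\in E$.
\end{proof}

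\begin{lemma}\label{lem:limits}
Let $C$ be compact and metrizable, and let $p_m:X\to\Prob(C)$ be Borel. Then there are convex combinations $p'_m$ of $\{p_j:j\ge m\}$ such that $p'_m(x)$ converges weak* for almost every $x$.
\end{lemma}

\begin{proof}
Take a dense sequence $(f_i)$ in the unit ball of the continuous functions on $C$. The maps $x\mapsto(2^{-i}\int f_i\,dp_m(x))_i$ are bounded in the Hilbert space $L^2(X;\ell^2)$. Apply Mazur's lemma to a weak limit point, and pass to an almost everywhere convergent subsequence.
\end{proof}

\subsection{Gauges}

The next definition lets us treat matrices and isometries of hyperbolic spaces together. One should read $\kappa(g)$ as the contraction ratio of $g$, and $\theta(a,b)$ as the angle at which $a$ meets $b$.

\begin{definition}
A \defn{gauge} on an lcsc group $H$ consists of continuous submultiplicative functions $N,M:H\to(0,\infty)$ with $N(1)=M(1)=1$, and a function $\theta:H^2\to(0,1]$, such that the following hold with $\kappa:=M/N^2$.
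\begin{enumerate}[(G1)]
\item $\theta(a,b)\le\dfrac{N(ab)}{N(a)N(b)}\le2\theta(a,b)$.
\item $|\theta(a,bc)-\theta(a,b)|\le\dfrac{\kappa(b)}{\theta(b,c)}$ and $|\theta(ab,c)-\theta(b,c)|\le\dfrac{\kappa(b)}{\theta(a,b)}$.
\item The following pseudometric is continuous:
\[
\varrho(g,h):=\sup_{a\in H}\max\big\{|\theta(a,g)-\theta(a,h)|,\ |\theta(g^{-1},a)-\theta(h^{-1},a)|\big\}.
\]
\end{enumerate}
\end{definition}

By (G1),
\begin{equation}\label{eq:kappa}
\kappa(ab)\le\kappa(a)\kappa(b)/\theta(a,b)^2.
\end{equation}
Put $\bar\kappa(g):=\max\{\kappa(g),\kappa(g^{-1})\}$ and $\bar N(c):=2N(c)N(c^{-1})$. Both $\theta(g,c)$ and $\theta(c^{-1},g^{-1})$ are at least $1/\bar N(c)$. Therefore
\begin{equation}\label{eq:perturb}
\varrho(g,gc)\le\bar N(c)\,\bar\kappa(g),\qquad
\bar\kappa(gc)\le\bar N(c)^2\,\bar\kappa(c)\,\bar\kappa(g).
\end{equation}

\begin{definition}
An lcsc group $H$ is \defn{gauged} if it has a continuous, symmetric, subadditive function $\ell:H\to[0,\infty)$, finitely many gauges $(N_j,M_j,\theta_j)$, and finitely many continuous homomorphisms $\chi_i:H\to\RR$, such that for some constant $C$:
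\begin{enumerate}[(a)]
\item $\int_He^{-C\ell}<\infty$;
\item each of $|\log N_j|$, $|\log M_j|$ and $|\chi_i|$ is at most $C(1+\ell)$;
\item $\ell\le C\big(1+\sum_j\log(1/\kappa_j)+\sum_i|\chi_i|\big)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:examples}
The following groups are gauged:
\begin{enumerate}[(1)]
\item $\GL_d(k)$ for a local field $k$;
\item the discrete groups $\GL_d(\ZZ[1/m])$ and $\GL_d\big((\ZZ/p)[t,1/f]\big)$, for $p$ prime and $m,f\ne0$;
\item finitely generated groups with isometric actions on finitely many Gromov hyperbolic spaces, such that an orbit map into the product is a quasi-isometric embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use Euclidean norms if $k$ is Archimedean and maximum norms otherwise. For a matrix $b$, rows $u,u'$ and columns $v,v'$, we have
\[
(ubv)(u'bv')-(ubv')(u'bv)=(u\wedge u')(\wedge^2b)(v\wedge v').
\]
Substitute $u=u_0a$ and $v=cv_0$, and take suprema over unit vectors $u_0,u',v_0,v'$. This gives
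\[
\big|\,\|abc\|\,\|b\|-\|ab\|\,\|bc\|\,\big|\le\|a\|\,\|{\wedge^2}b\|\,\|c\|.
\]
For $1\le j<d$ put $N_j(g):=\|{\wedge^j}g\|$, $M_j(g):=\|{\wedge^2}(\wedge^jg)\|$ and $\theta_j(a,b):=N_j(ab)/(N_j(a)N_j(b))$. Apply the last inequality to $j$-th exterior powers. Dividing by $N_j(a)N_j(b)N_j(bc)$, or by $N_j(ab)N_j(b)N_j(c)$, gives (G2). Replacing $g$ by $gc$ changes $\theta_j(a,g)$ and $\theta_j(g^{-1},a)$ by a factor of at most $N_j(c)N_j(c^{-1})$, which gives (G3).

Let $s_1\ge\dots\ge s_d$ be the singular values of $g$, from its Cartan decomposition. Then $\kappa_j(g)=s_{j+1}/s_j$. Put $\ell(g):=\max\{\log\|g\|,\log\|g^{-1}\|\}=\max_i|\log s_i|$ and $\chi:=\log|\det|$. Then (b) and (c) hold. For integers $r\ge1$, the set $\{\ell\le r\}$ lies in the $r$-th power of a fixed compact set. Its Haar measure therefore grows at most exponentially, which gives (a).

(2) Use the data of (1) at the infinite place and at the places dividing $m$, respectively $f$, and add the lengths. If $\ell(g)\le r$, the entries of $g$ have numerators and denominators of absolute value $e^{O(r)}$, respectively of degree $O(r)$. This gives (a).

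(3) Let $\ell$ be the word length. Consider one of the spaces, with base point $o$ and Gromov product $(\cdot|\cdot)_o$. Choose $\eps>0$ so small that $\rho(x,y):=e^{-\eps(x|y)_o}$ satisfies
\[
\rho(x,z)\le\sqrt2\max\{\rho(x,y),\rho(y,z)\}.
\]
Let $\hat\rho(x,y)$ be the infimum of $\sum_i\rho(x_{i-1},x_i)$ over chains from $x$ to $y$ with at least one step. It satisfies the triangle inequality, and $\hat\rho\le\rho\le2\hat\rho$. The last bound is the usual induction on the number of steps: split a chain at a step that has at most half of the sum on each side.

Put $N(g):=e^{\eps d(o,go)/2}$, $M:=1$ and $\theta(a,b):=\hat\rho(a^{-1}o,bo)$. Since $\rho(a^{-1}o,bo)=N(ab)/(N(a)N(b))$, we have (G1). Next,
\[
|\theta(a,bc)-\theta(a,b)|\le\rho(bo,bco)=\frac{N(c)}{N(b)N(bc)}\le\frac{\kappa(b)}{\theta(b,c)},
\]
and the other half of (G2) is symmetric. Condition (G3) is automatic for discrete groups. Finally $\log(1/\kappa(g))=\eps d(o,go)$, so (b) and (c) follow from the assumption on the orbit map. Condition (a) holds for any word length.
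\end{proof}

\section{Ping-pong forests}\label{sec:pingpong}

\subsection{For cocycles into gauged groups}

A Borel graph $T\subseteq E$ is \defn{ergodic relative to $E$} if every $\EE_T$-invariant Borel set is $E$-invariant modulo a null set. This subsection proves the following.

\begin{theorem}\label{thm:pingpong}
Let $E$ be a quasi-pmp CBER with a nonamenable cocycle $\alpha$ into a gauged group $H$. Then there are a non-null $E$-invariant Borel set $X'$ and a Borel forest $T\subseteq E|X'$ that is ergodic relative to $E|X'$ and contains a thick forest on $X'$.
\end{theorem}

We start with a random walk. Write $E$ minus the diagonal as an increasing union of Borel graphs $G_m$, $m\ge1$, where $G_m$ has degrees at most $m$, and $\ell(\alpha(x,y))\le m$ and $|\log\w^x(y)|\le m$ on its edges. For $y\ne x$ put
\[
P(x,y):=\min\{1,\w^x(y)\}\sum_{m:\,(x,y)\in G_m}\frac1{m2^{m+1}},
\]
and let $P(x,x)\ge\frac12$ be the remaining mass. The kernel $P$ is positive on all of $E$. By flip invariance of \eqref{eq:size}, it is reversible with respect to $\mu$.

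Let $(x_n)_{n\in\ZZ}$ be the stationary Markov chain, and let $\sigma$ be the shift on its path space. Given $x_0$, the rays $(x_n)_{n\ge0}$ and $(x_{-n})_{n\ge0}$ are independent and identically distributed. Both $\ell(\alpha(x_0,x_1))$ and $\log\w^{x_0}(x_1)$ are integrable. As for any stationary Markov chain, shift-invariant events are, modulo null sets, of the form $\{x_0\in Z\}$ with $Z$ invariant. By reversibility, an integrable antisymmetric function of $(x_0,x_1)$ has integral zero over each such event. Birkhoff's theorem thus gives
\begin{equation}\label{eq:centered}
\tfrac1n\chi_i(\alpha(x_0,x_n))\to0\quad\text{and}\quad\tfrac1n\log\w^{x_0}(x_n)\to0\qquad\text{almost surely.}
\end{equation}
By Kingman's subadditive ergodic theorem, $\frac1n\ell(\alpha(x_0,x_n))$ converges almost surely and in $L^1$. Its limit is the \defn{drift}.

\begin{lemma}\label{lem:drift}
The drift is positive with positive probability.
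\end{lemma}

\begin{proof}
Suppose that it vanishes almost surely. Let $p_0$ be the uniform density on a compact neighborhood of $1\in H$, and put $p_n(x):=\sum_yP^n(x,y)\,\alpha(x,y)p_0$. Then
\[
p_{n+1}(x)=\sum_yP(x,y)\,\alpha(x,y)p_n(y).
\]
The entropy $h(p):=-\int_Hp\log p$ is invariant under left translation and satisfies
\[
-\log\|p\|_\infty\le h(p)\le C\int_H\ell p+\log\int_He^{-C\ell}.
\]
So $h_n:=\int h(p_n(x))\,d\mu(x)$ is finite and is $o(n)$. Stationarity and Pinsker's inequality give
\begin{align*}
h_{n+1}-h_n&=\int\sum_yP(x,y)\,D_{\mathrm{KL}}\big(\alpha(x,y)p_n(y)\,\big\|\,p_{n+1}(x)\big)\,d\mu(x)\\
&\ge\frac12\int\sum_yP(x,y)\,\|\alpha(x,y)p_n(y)-p_{n+1}(x)\|_1^2\,d\mu(x).
\end{align*}
The left side tends to zero along a subsequence. Since $P$ is positive on $E$, including the diagonal, \eqref{eq:reiter} holds along that subsequence. So $\alpha$ is amenable, a contradiction.
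\end{proof}

Put $a_n:=\alpha(x_{-n},x_0)$ and $b_n:=\alpha(x_0,x_n)$. For each gauge, Kingman's theorem shows that $\frac1n\log N(b_n)$ and $\frac1n\log M(b_n)$ converge almost surely and in $L^1$ to invariant functions. It applies to $a_n$ as well, and the limits are the same because $a_n=b_n\circ\sigma^{-n}$.

By Lemma~\ref{lem:drift}, \eqref{eq:centered} and condition (c), some gauge has $\lim\frac1n\log\kappa(b_n)<0$ whenever $x_0$ lies in a certain non-null invariant set $X'$. Fix this gauge and assume from now on that $X=X'$. Then $\kappa(a_n)$ also decays exponentially, and by time reversal so does $\kappa(b_n^{-1})$. Thus $\bar\kappa(b_n)$ almost surely decays exponentially.

Let $\Xi$ be the metric completion of $(H,\varrho)$, which is Polish by (G3). We identify elements of $H$ with their images in $\Xi$. The function $\tau(g,h):=\theta(g^{-1},h)$ is $1$-Lipschitz in each variable, so it extends to $\Xi^2$.

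\begin{lemma}\label{lem:transverse}
Almost surely $b_n$ converges in $\Xi$. Let $\nu_x$ be the law of the limit given $x_0=x$. For almost every $x$, we have $\tau>0$ almost everywhere with respect to $\nu_x\times\nu_x$.
\end{lemma}

\begin{proof}
By integrability, $\log\bar N(\alpha(x_n,x_{n+1}))=o(n)$ almost surely. So \eqref{eq:perturb} shows that $b_n$ converges exponentially fast to a point $\xi^+$. Likewise $a_n^{-1}$ converges exponentially fast to a point $\xi^-$. Given $x_0$, these two points are independent with law $\nu_{x_0}$.

On the event $\tau(\xi^-,\xi^+)=0$, the numbers $\theta(a_n,b_n)$ decay exponentially. On the other hand $a_nb_n=b_{2n}\circ\sigma^{-n}$, so
\[
\tfrac1n\big(\log N(a_nb_n)-\log N(a_n)-\log N(b_n)\big)\longrightarrow0\quad\text{in }L^1.
\]
By (G1), the event is null.
\end{proof}

\begin{lemma}\label{lem:directions}
There are Borel maps $\xi_i:X\to\Xi$ and $\eps_i:X\to(0,1]$, $i\in\NN$, such that for almost every $x$, each $\xi_i(x)$ lies in the support of $\nu_x$ and
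\[
\tau(\xi_i(x),\xi_j(x))\ge\max\{\eps_i(x),\eps_j(x)\}\qquad\text{for }i\ne j.
\]
\end{lemma}

\begin{proof}
Choose a Borel map $\Phi:X\times[0,1]\to\Xi$ such that $\Phi(x,\cdot)$ pushes Lebesgue measure to $\nu_x$. By Fubini's theorem there is a sequence $(u_k)$ such that, for almost every $x$, the points $\eta_k:=\Phi(x,u_k)$ have three properties. They lie in the support of $\nu_x$, they satisfy $\tau(\eta_k,\eta_l)>0$ for $k\ne l$, and a subsequence of $(\eta_k)_{k\ge1}$ converges to $\eta_0$.

Let $(\xi_i(x))_i$ be such a subsequence, chosen in a Borel way. Let $\eps_i(x)$ be the infimum of $\tau(\xi_i(x),\xi_j(x))$ and $\tau(\xi_j(x),\xi_i(x))$ over $j\ne i$. These terms are positive and have positive limits as $j\to\infty$, so $\eps_i(x)>0$.
\end{proof}

\begin{definition}
A pair $(x,y)\in E$ \defn{has direction $i$} if $\varrho(\alpha(x,y),\xi_i(x))<\eps_i(x)/4$. It is an \defn{$i$-arrow} if $(x,y)$ has direction $2i$, the pair $(y,x)$ has direction $2i+1$, and
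\[
\bar\kappa(\alpha(x,y))\le\eps_{2i}(x)\,\eps_{2i+1}(y)/32.
\]
\end{definition}

\begin{lemma}[Ping-pong]\label{lem:free}
Let $\varphi_i$, $i\in\NN$, be partial injections such that the graph of $\varphi_i$ consists of $i$-arrows. Then no nonempty reduced word in the $\varphi_i^{\pm1}$ has a fixed point. Thus the symmetrized graphs of the $\varphi_i$ are disjoint, and their union is a forest.
\end{lemma}

\begin{proof}
If $(x,y)$ and $(x,z)$ have directions $i\ne j$, then Lemma~\ref{lem:directions} and the Lipschitz property of $\tau$ give
\[
\theta(\alpha(y,x),\alpha(x,z))\ge\tfrac12\max\{\eps_i(x),\eps_j(x)\}.
\]
Let $y_0,\dots,y_m$ be the successive images of a point under a reduced word. Put $g_k:=\alpha(y_{k-1},y_k)$. Put $\theta_k:=\theta(g_k,g_{k+1})$ for $0<k<m$, and $\theta_0=\theta_m:=1$. Since the word is reduced, the two steps at each intermediate point use different directions. Hence
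\[
\kappa(g_k)\le\theta_{k-1}\theta_k/8\qquad(1\le k\le m).
\]
We claim that $\theta(g_1\cdots g_k,g_{k+1})\ge\theta_k/2$ for $0<k<m$. This is clear for $k=1$. For $k>1$, (G2) and induction give
\[
|\theta(g_1\cdots g_k,g_{k+1})-\theta_k|\le\frac{\kappa(g_k)}{\theta_{k-1}/2}\le\frac{\theta_k}4.
\]
Now \eqref{eq:kappa} yields
\[
\kappa(g_1\cdots g_m)\le\prod_{k=1}^m\frac{\theta_{k-1}\theta_k}8\prod_{k=1}^{m-1}\frac4{\theta_k^2}=\frac{4^{m-1}}{8^m}<1=\kappa(1).
\]
So $\alpha(y_0,y_m)\ne1$, and therefore $y_0\ne y_m$.
\end{proof}

Next we show that arrows are abundant, with control on the weights. We use Atkinson's theorem \cite{Atk}, which the ergodic decomposition extends to the following form. Let $\sigma$ be a pmp automorphism, and let $f\in L^1$ have Birkhoff sums $S_nf=o(n)$ almost everywhere. Then for every measurable $W$ and $\delta>0$, almost every $\omega\in W$ has infinitely many $n\ge1$ with $\sigma^n\omega\in W$ and $|S_nf(\omega)|<\delta$.

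\begin{lemma}\label{lem:arrows}
Let $i\in\NN$, let $\gamma$ be a Borel automorphism with graph in $E$, and let $B$ be a non-null Borel set. Then there are $E$-related points $x,x'\in B$ such that $\frac12\le\w^x(x')\le2$ and $(x,\gamma x')$ is an $i$-arrow.
\end{lemma}

\begin{proof}
Shrink $B$ so that, for $x\in B$, both $\eps_{2i}(x)$ and $\eps_{2i+1}(\gamma x)$ are at least some $\eps>0$, and $\alpha(x,\gamma x)$ lies in a fixed compact set. By \eqref{eq:perturb} there is $\eta>0$ such that, for every $c$ in that compact set,
\[
\bar\kappa(g)<\eta\quad\Longrightarrow\quad\varrho(g,gc)<\eps/8\ \text{ and }\ \bar\kappa(gc)\le\eps^2/32.
\]
Let $W$ be the event that $x_0\in B$ and, for all $n\ge n_0$,
\begin{gather}
\varrho\big(\alpha(x_0,x_n),\xi_{2i}(x_0)\big)<\eps/8,\qquad\bar\kappa(\alpha(x_0,x_n))<\eta,\label{eq:future}\\
\varrho\big(\alpha(\gamma x_0,x_{-n}),\xi_{2i+1}(\gamma x_0)\big)<\eps/4.\label{eq:past}
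\end{gather}
Given $x_0$, condition \eqref{eq:future} holds for all large $n$ with positive probability, because $\xi_{2i}(x_0)$ is in the support of $\nu_{x_0}$. So does \eqref{eq:past}, because the backward walk can first step to $\gamma x_0$. The two conditions are independent given $x_0$. Hence $W$ has positive probability if $n_0$ is large.

By \eqref{eq:centered} and Atkinson's theorem, there are a path $\omega\in W$ and $n\ge n_0$ with $\sigma^n\omega\in W$ and $|\log\w^{x_0}(x_n)|<\log2$. Put $x:=x_0$ and $x':=x_n$. We have $\alpha(x,\gamma x')=\alpha(x,x')\alpha(x',\gamma x')$. So \eqref{eq:future} for $\omega$ shows that $(x,\gamma x')$ has direction $2i$ and satisfies the bound on $\bar\kappa$. Condition \eqref{eq:past} for $\sigma^n\omega$ shows that $(\gamma x',x)$ has direction $2i+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pingpong}]
Fix a countable group of Borel automorphisms that generates $E$. Fix also a refining sequence of finite Borel partitions that generates the Borel $\sigma$-algebra. List all pairs of such an automorphism and such a partition as $(\gamma_i,\mathcal P_i)_{i\in\NN}$, with each pair occurring infinitely often.

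Let $\psi_i$ be a maximal Borel partial injection $x\mapsto x'$ within $E$ subject to these conditions: $x$ and $x'$ lie in one cell of $\mathcal P_i$, we have $\frac12\le\w^x(x')\le2$, and $(x,\gamma_ix')$ is an $i$-arrow. The set $\dom\psi_i\cup\ran\psi_i$ is conull. Otherwise Lemma~\ref{lem:arrows}, applied to its complement in some cell, would contradict maximality.

Let $T_i$ be the symmetrized graph of $\gamma_i\psi_i$. By Lemma~\ref{lem:free}, $T:=\bigcup_iT_i$ is a forest. If $\gamma_i$ is the identity, then $T_i$ has degree $1$ or $2$ almost everywhere and its weight ratios lie in $[\frac12,2]$. Thus $\size(T_i)\ge\mu(X)/4$. The union of $5\cdot10^5$ such graphs is a thick forest on $X$.

It remains to prove relative ergodicity. Let $Z$ be $\EE_T$-invariant, let $\gamma$ be in the generating group, and put $Z':=Z\setminus\gamma^{-1}Z$. Given $\delta>0$, choose $i$ such that $\gamma_i=\gamma$ and some union $Q$ of cells of $\mathcal P_i$ has $\mu(Q\triangle Z')<\delta$.

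If $x\in Z\cap\dom\psi_i$, then $\gamma\psi_ix\in Z$. So $x$ and $\psi_ix$ never both lie in $Z'$. Therefore $\psi_i$ and $\psi_i^{-1}$, where defined, map $Z'\cap Q$ into $Q\setminus Z'$. They distort measure by a factor of at most $2$, and their domains cover almost all of $X$. Hence $\mu(Z'\cap Q)\le4\delta$ and $\mu(Z')\le5\delta$. So $Z'$ is null for every $\gamma$, as required.
\end{proof}

\subsection{For cocycles into general linear groups}

The counting in Lemma~\ref{lem:examples}(2) fails over rings such as $\ZZ[t]$. We get around this by specializing the variables.

\begin{theorem}[Specialization]\label{thm:special}
Let $\alpha$ be a nonamenable cocycle from a quasi-pmp CBER into a finitely generated linear group $\Gamma$. Then there is a homomorphism $\phi$ from $\Gamma$ to one of the groups in Lemma~\ref{lem:examples}(2) such that $\phi\circ\alpha$ is nonamenable.
\end{theorem}

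Let $L$ be a countable field with a discrete valuation $v$, valuation ring $O$ and uniformizer $\pi$. A \defn{lattice} is the $O$-span of a basis of $L^d$. Lattices $\Lambda,\Lambda'$ are \defn{$R$-close} if $\pi^R\Lambda\subseteq\Lambda'\subseteq\pi^{-R}\Lambda$. In the next lemma it is essential that the support bound is linear in $R$.

\begin{lemma}\label{lem:sector}
Let $R,J\ge1$ be integers. To each lattice $\Lambda$ and full flag $F$ in $L^d$ one can assign a probability measure $\lambda_{\Lambda,F}$ on the lattices that are $3dJR$-close to $\Lambda$. The assignment is $\GL_d(L)$-equivariant, and
\[
\|\lambda_{\Lambda,F}-\lambda_{\Lambda',F}\|_1\le2d/J\qquad\text{whenever $\Lambda,\Lambda'$ are $R$-close.}
\]
\end{lemma}

\begin{proof}
Write $F=(F_1\subset\dots\subset F_d)$. For a nonincreasing integer vector $n=(n_1,\dots,n_d)$ put
\[
\Lambda[n]:=\sum_i\pi^{-n_i}(\Lambda\cap F_i).
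\]
Let $\lambda_{\Lambda,F}$ be the law of $\Lambda[n]$ when the $n_i$ are independent and $n_i-3(d-i)JR$ is uniform on $\{0,\dots,JR-1\}$. Equivariance and the support bound are clear.

Choose a basis $(e_i)$ of $\Lambda$ such that $e_1,\dots,e_i$ span $\Lambda\cap F_i$ for each $i$. Then $\Lambda[n]$ has basis $(\pi^{-n_i}e_i)$. Choose such a basis $(e'_i)$ for $\Lambda'$ too. We have $e'_i=\sum_{j\le i}u_{ji}e_j$, where $v(u_{ji})\ge-R$ and $\delta_i:=v(u_{ii})\in[-R,R]$. Thus
\[
\pi^{-n_i}e'_i=\sum_{j\le i}\big(u_{ji}\pi^{n_j-n_i-\delta_j}\big)\,\pi^{-(n_j-\delta_j)}e_j.
\]
Since $n_j-n_i\ge2R$ for $j<i$, these coefficients lie in $O$, and the diagonal ones are units. Hence $\Lambda'[n]=\Lambda[n-\delta]$. Translation by $\delta$ changes the law of $n$ by at most $2d/J$ in $\ell^1$.
\end{proof}

Now let $c_1,\dots,c_r\in L$ and put
\[
A:=L\big[t,(t-c_1)^{-1},\dots,(t-c_r)^{-1}\big]\subseteq K:=L(t).
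\]
For $a\in L\setminus\{c_1,\dots,c_r\}$, let $\phi_a$ denote evaluation at $t=a$ on $A$, on $A^d$ and on $\GL_d(A)$.

\begin{lemma}\label{lem:onevariable}
Let $\alpha:E\to\Gamma\le\GL_d(A)$ be a cocycle. If every $\phi_a\circ\alpha$ is amenable, then $\alpha$ is amenable.
\end{lemma}

\begin{proof}
Fix $c\in\{c_1,\dots,c_r,\infty\}$. Let $\ord$ be the order of vanishing at $c$, a discrete valuation on $K$. For a vector, $\ord$ means the minimum over the coordinates. Let $D_c$ be the countable $\Gamma$-set of $\ord$-lattices in $K^d$. We first show that $\alpha$ is $D_c$-amenable, by approximating $\ord$ with $v$.

Put $a_m:=c+\pi^m$, or $a_m:=\pi^{-m}$ if $c=\infty$. For large $m$ the map $\phi_m:=\phi_{a_m}$ is defined. For each nonzero $f\in A$,
\begin{equation}\label{eq:approx}
v(\phi_mf)/m\longrightarrow\ord f.
\end{equation}
The group $\Gamma$ acts on the compact metrizable space $C:=[-\infty,\infty]^{A^d}$ by permuting coordinates. For a $v$-lattice $\Lambda\subseteq L^d$, define $\beta_m(\Lambda)\in C$ by
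\[
\beta_m(\Lambda)(u):=\tfrac1m\sup\{j:\phi_mu\in\pi^j\Lambda\}.
\]
Then $\beta_m(\phi_m(g)\Lambda)=g\beta_m(\Lambda)$ for $g\in\Gamma$.

Let $C_0\subseteq C$ be the invariant Borel set of those $\beta$ such that $\beta(0)=\infty$, the difference $\beta-\ord$ is bounded on $A^d\setminus\{0\}$, and
\[
\beta(u+u')\ge\min\{\beta(u),\beta(u')\},\qquad\beta(fu)=\ord f+\beta(u)\quad(0\ne f\in A).
\]
Each $\beta\in C_0$ extends to $K^d$ by the last rule, and $\{u\in K^d:\beta(u)\ge0\}$ is an $\ord$-lattice. This defines an equivariant Borel map $C_0\to D_c$. By \eqref{eq:approx}, if lattices $\Lambda_m$ are $O(m)$-close to the standard lattice $\Lambda_0$ of $L^d$, then every subsequential limit of $\beta_m(\Lambda_m)$ lies in $C_0$.

Let $\eps>0$. Choose a finite $S\subseteq\Gamma$ that contains $\alpha(x,y)$ outside a set of pairs of measure $\eps$. By \eqref{eq:approx} there is an integer $b$ such that $\phi_m(s)\Lambda_0$ is $bm$-close to $\Lambda_0$ for all $s\in S$ and all large $m$. Take the measures $\lambda^m_{\Lambda,F}$ of Lemma~\ref{lem:sector}, with $R=bm$ and a fixed $J\ge2d/\eps$.

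Since $\phi_m\circ\alpha$ is amenable, there is a Borel map $q_m$ from $X$ to probability measures on the full flags of $L^d$ such that
\[
\|q_m(x)-\phi_m(\alpha(x,y))q_m(y)\|_1\le\eps
\]
outside a set of pairs of measure $2^{-m}\eps$. Put
\[
p_m(x):=(\beta_m)_*\sum_Fq_m(x)(F)\,\lambda^m_{\Lambda_0,F}\in\Prob(C).
\]
Outside a single set of pairs of measure at most $2\eps$, we have for all large $m$
\[
\|p_m(x)-\alpha(x,y)p_m(y)\|\le2\eps
\]
in total variation norm. Let $p(x)$ be a limit of convex combinations, as in Lemma~\ref{lem:limits}. The norm is convex and weak* lower semicontinuous, so $p$ satisfies the same bound. The lattices used in $p_m$ are $3dJbm$-close to $\Lambda_0$, so $p(x)$ is supported on $C_0$. Pushing $p$ to $D_c$ and letting $\eps\to0$ proves that $\alpha$ is $D_c$-amenable.

Therefore $\alpha$ is $D$-amenable for $D:=\prod_cD_c$. Let $\Gamma_\delta$ be the stabilizer of a point $\delta\in D$. For $g\in\Gamma_\delta$, the coefficients of the characteristic polynomial lie in $A$ and have no pole at $c_1,\dots,c_r,\infty$. So they are constant. Fix any $a$. Every element of $\Gamma_\delta\cap\ker\phi_a$ is then unipotent, so this group is nilpotent by Kolchin's theorem.

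The restriction of $\alpha$ to $\alpha^{-1}(\Gamma_\delta)$ is $\phi_a(\Gamma)$-amenable, and $\Gamma_\delta$ acts on $\phi_a(\Gamma)$ with this nilpotent group as its point stabilizer. By Lemma~\ref{lem:transitive}, the restriction is amenable. A second application of that lemma shows that $\alpha$ is amenable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
The matrix entries of $\Gamma$ generate a finitely generated field. We induct on its transcendence degree. If this field is finite or global, restriction of scalars makes $\Gamma$ linear over $\QQ$ or $(\ZZ/p)(t)$. Being finitely generated, $\Gamma$ then lies in a group of the required form.

Otherwise the field is finite over $L_0(t)$, where $L_0$ is an infinite finitely generated field of smaller transcendence degree. By restriction of scalars, $\Gamma\le\GL_d(L_0(t))$ for some $d$. Take a finite extension $L$ of $L_0$ over which the denominators of a finite symmetric generating set split. Then $\Gamma\le\GL_d(A)$ with $A$ as above. The field $L$ is infinite and finitely generated, so it has a nontrivial discrete valuation. By Lemma~\ref{lem:onevariable}, some $\phi_a\circ\alpha$ is nonamenable. Apply the induction hypothesis to $\phi_a(\Gamma)\le\GL_d(L)$.
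\end{proof}

\section{Forests inside a prescribed graph}\label{sec:routing}

Replacing each edge of a forest in $\EE_G$ by a $G$-path creates cycles wherever the paths meet. We pass to a forest so sparse that only the paths of adjacent edges meet.

\begin{theorem}\label{thm:routing}
Let $G$ be a locally countable quasi-pmp Borel graph. If $\EE_G$ contains a thick forest, then $G$ contains a nowhere amenable spanning Borel subforest on some non-null $\EE_G$-invariant Borel set.
\end{theorem}

\begin{proof}
Let $T\subseteq\EE_G$ be a thick forest on $Y_0$. For each edge of $T$, choose in a Borel way a $G$-path joining its endpoints, called its \defn{route}.

\emph{Step 1: bounded routes and large degrees.}
Write $G$ as an increasing union of Borel graphs $G_L$ with degrees at most $L$. Keep only the $T$-edges whose routes lie in $G_L$ and have length at most $L$. For large $L$, they still have size greater than $10^5\mu(Y_0)$. Fix such an $L$.

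Now delete all vertices of degree at most $10^5$, and repeat this countably many times. Deleting a set $Z$ of such vertices lowers the size by at most $10^5\mu(Z)$. So we are left with a forest $T_0$ on a non-null set $Y$. All its degrees lie in $(10^5,10^6]$. There is also a constant $\Delta$ such that each route meets at most $\Delta$ routes.

\emph{Step 2: a sparse forest.}
Let $n$ be a large even integer. A \defn{segment} is a simple $T_0$-path of length $n$. Its \defn{trace} is the union of the routes of its edges. Each point of $Y$ is an endpoint of at least $10^{5n}$ segments. Each edge lies in at most $n10^{6n}$ segments, so the trace of a segment meets the traces of at most $\Delta n^210^{6n}$ segments.

Choose a Borel coloring of $X$ by $\NN$ in which distinct points at $G_L$-distance at most $2nL$ have different colors. Select each color independently with probability $q:=10^{-4n}$, and let $B\subseteq Y$ be the set of points with a selected color. This is a standard way to simulate local randomness; compare \cite{AW}.

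Call a segment \defn{open} if both endpoints lie in $B$. Call an open segment \defn{good} if both of the following hold.
\begin{enumerate}[(a)]
\item No other open segment shares with it an endpoint and the first $n/2$ edges from that endpoint.
\item Every open segment whose trace meets its trace shares an endpoint with it.
\end{enumerate}
Given that a segment is open, it fails to be good with probability at most
\[
2\cdot10^{3n}q+\Delta n^210^{6n}q^2=2\cdot10^{-n}+\Delta n^210^{-2n}.
\]
Fix $n$ so that this is at most $\frac12$.

Let $T'$ be the graph on $B$ that joins the endpoints of good segments. It is locally finite. It is also a forest. Indeed, by (a), consecutive segments of a nonbacktracking $T'$-path cancel fewer than $n/2$ edges of each other, so the path cannot close up in the forest $T_0$.

The endpoints $x,y$ of a segment satisfy $\w^x(y)\ge2^{-n}$. Hence the expectation of $\size(T')$ is at least
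\[
\tfrac12\,\mu(Y)\cdot10^{5n}\cdot2^{-n}\cdot\tfrac12q^2=\tfrac14\,5^nq\,\mu(Y).
\]
The expectation of $\mu(B)$ is $q\mu(Y)$, which is smaller. Fix a selection of colors with $\size(T')>\mu(B)$. By Lemma~\ref{lem:size}, $T'$ is nonamenable. By \cite{TTD}, its components with at least three nonvanishing ends form a non-null set.

\emph{Step 3: cutting the remaining cycles.}
Let $G'\subseteq G_L$ be the union of the traces of the good segments. By (b), each component of $G'$ is the union of the traces of the edges of a single component of $T'$.

Suppose that this $T'$-component has at least three nonvanishing ends. Then it has a vertex $x$ whose removal leaves three nonvanishing subtrees $S_1,S_2,S_3$, and possibly other subtrees. Remove from $G'$ the finitely many vertices in the traces of the edges at $x$. Let $U_j$ be what remains of the traces of the edges of $S_j$. By (b), traces from different subtrees are disjoint. So the sets $U_j$ are pairwise disjoint and have finite boundary in $G'$. Each $U_j$ contains all but finitely many vertices of $S_j$, so it is nonvanishing. This component of $G'$ thus has at least three nonvanishing ends.

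Theorem~\ref{thm:CTT} now gives a nowhere amenable Borel subforest of $G'$ on a non-null set $Z$. Join each point of $[Z]_{\EE_G}\setminus Z$, in a Borel way, to one $G$-neighbor that is closer to $Z$. The result is a spanning forest of $[Z]_{\EE_G}$. It is nowhere amenable, because each of its non-null invariant sets meets $Z$ in a non-null set.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Free actions of countable groups}

Let $\mathcal T$ be the class of countable groups $\Gamma$ such that every quasi-pmp CBER with a nonamenable cocycle into $\Gamma$ contains a thick forest.

\begin{proposition}\label{prop:class}
The class $\mathcal T$ is closed under subgroups, increasing unions and extensions. It contains all countable amenable groups and all groups listed in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Subgroups, increasing unions and amenable groups are covered by the remarks after Definition~\ref{def:amenable}. Let $\Lambda$ be normal in $\Gamma$, and let $\alpha:E\to\Gamma$ be nonamenable. By Lemma~\ref{lem:transitive}, either its image in $\Gamma/\Lambda$ or its restriction to $\alpha^{-1}(\Lambda)$ is nonamenable. This gives closure under extensions.

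Countable gauged groups belong to $\mathcal T$ by Theorem~\ref{thm:pingpong}. By Theorem~\ref{thm:special} so do finitely generated linear groups, and hence all countable linear groups. Hyperbolic groups satisfy Lemma~\ref{lem:examples}(3). By Bestvina, Bromberg and Fujiwara \cite{BBF}, a mapping class group has a finite-index subgroup that acts on finitely many hyperbolic spaces, with quasi-isometrically embedded orbits in their product. We may take this subgroup to be normal, and it is gauged by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The argument works for every $\Gamma\in\mathcal T$. By measure exhaustion, there is an invariant Borel set $X_1$ of largest measure on which $G$ has a nowhere amenable spanning subforest. Suppose that $G$ is nonamenable on $X_0:=X\setminus X_1$. The cocycle on $\EE_G|X_0$ defined by $x=\alpha(x,y)y$ is proper, so it is nonamenable by Lemma~\ref{lem:proper}. Hence $\EE_G|X_0$ contains a thick forest. Theorem~\ref{thm:routing} then contradicts the maximality of $X_1$.
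\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
As above, $\alpha:E\to\Gamma$ is nonamenable. We first find a non-null set $Y$ and an ergodic forest $T\subseteq E|Y$ that contains a thick forest $T_1$ on $Y$.

If $\Gamma$ is hyperbolic, Theorem~\ref{thm:pingpong} gives this with $Y=X$. If $\Gamma$ is linear, apply Theorem~\ref{thm:special} first. If $\Gamma$ is a mapping class group, let $\Lambda$ be a gauged normal subgroup of finite index. Each $E$-class contains at most $[\Gamma:\Lambda]$ classes of $\alpha^{-1}(\Lambda)$, so this subrelation has finitely many ergodic components. By Lemma~\ref{lem:transitive}, $\alpha$ is nonamenable on one of them, say $Y$. Apply Theorem~\ref{thm:pingpong} there.

Join each point outside $Y$, in a Borel way, to one $E$-related point of $Y$. This extends $T$ to an ergodic nonamenable forest on $X$.

Now suppose that $E$ is pmp. Every ergodic locally countable quasi-pmp graph has an ergodic hyperfinite subgraph \cite[Theorem~1.3]{Ts}. Let $T_0\subseteq T$ be one, and use $T_0\cup T_1$ in place of $T$ above. The resulting forest on $X$ is ergodic, and its cost is finite and greater than $1$. A treeing attains the cost of its relation \cite{Gab}. Finally, an ergodic pmp CBER with cost in $(1,\infty)$ contains almost every orbit of a free ergodic pmp action of $\FF_2$ \cite[Propositions~13 and~14]{GL}; see also \cite[Section~2]{BHI}.
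\end{proof}

\subsection{Arbitrary graphs}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly (i) implies (ii). Assume (ii), and let $T\subseteq\EE_G$ be a nonamenable Borel forest. Orient its edges, and partition them into the graphs of countably many Borel partial injections. Label these by the free generators of $\FF_\infty\le\mathrm{SL}_2(\ZZ)$. Reading labels along paths defines a cocycle on $\EE_T$. Simple paths spell reduced words, so $y\mapsto\alpha(x,y)$ is injective and the cocycle is proper. It is nonamenable by Lemma~\ref{lem:proper}, which gives (iii).

Assume (iii). Then $\EE_G$ contains a thick forest, by Proposition~\ref{prop:class} or by Lemma~\ref{lem:examples}(1) and Theorem~\ref{thm:pingpong}. Theorem~\ref{thm:routing} gives (i).
\end{proof}

For example, suppose that a countable group contains $\FF_2$. Then the Schreier graph of each of its free pmp actions, for every generating set, has a nonamenable Borel subforest.

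\subsection{Locally compact groups and smooth actions}

For a free Borel action of an lcsc group $H$, a Borel set $Y$ is \defn{lacunary} if some neighborhood $U$ of the identity satisfies $Uy\cap Y=\{y\}$ for all $y\in Y$.

\begin{corollary}
Let $H$ be a closed, possibly nonunimodular, subgroup of $\GL_d(k)$, where $k$ is a local field. Let $Y$ be a lacunary Borel set for a free Borel action of $H$. Then every nonamenable quasi-pmp Borel graph on $Y$ whose edges lie within $H$-orbits contains a nonamenable Borel subforest.
\end{corollary}

\begin{proof}
By lacunarity, the orbit cocycle into $\GL_d(k)$ is proper. Apply Lemma~\ref{lem:proper} and Theorem~\ref{thm:criterion}.
\end{proof}

The last application makes no algebraic assumption on the group.

\begin{corollary}
Let a countable group act by $C^1$ diffeomorphisms on a manifold of dimension $d\ge1$, essentially freely with respect to a quasi-invariant probability measure. Suppose that there is no equivariant measurable family of probability measures on the projectivized tangent spaces. Then every Borel graph that generates the orbit equivalence relation contains a nonamenable Borel subforest.
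\end{corollary}

\begin{proof}
In a Borel trivialization of the tangent bundle, the derivative is a cocycle into $\GL_d(\RR)$. Suppose that it is amenable. Push the densities in \eqref{eq:reiter} to projective space by an orbit map, and take a limit using Lemma~\ref{lem:limits}. This gives an equivariant family of probability measures, contrary to the hypothesis. So Theorem~\ref{thm:criterion} applies.
\end{proof}

\end{document}
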